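\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\I}{\mathfrak{I}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\FK}[1]{\mathsf{FK}^+_X(#1)}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

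\title[Graph $C^*$-algebras with finitely many ideals]{Classification of graph $C^*$-algebras with finitely many ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a direct proof that filtered, ordered $K$-theory classifies all graph $C^*$-algebras with finitely many ideals up to stable isomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Each simple subquotient of a graph $C^*$-algebra is either $AF$ or purely infinite, and the main obstacle to classification has been that both kinds may occur in one algebra. Much of the work on this problem has been guided by the following conjecture of Eilers, Restorff and Ruiz (cf.~\cite[Conjecture~1.1]{ERR}).

\begin{conjecture}\label{conj}
Two graph $C^*$-algebras with the same finite primitive ideal space $X$ are stably isomorphic whenever their filtered, ordered $K$-theories over $X$ are isomorphic.
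\end{conjecture}

The main results of \cite{ERR} confirm this for several classes of algebras over \emph{fan spaces} and, sometimes assuming unitality or finitely generated $K$-theory, for all algebras with at most three primitive ideals and for 103 of the 125 types with four. The proofs follow \cite{ERRmixed}. They combine Kirchberg's classification of non-simple algebras \cite{Kir}, universal coefficient theorems such as those of \cite{MN,BK}, and the theory of absorbing extensions, with fullness of the extensions checked case by case.

We obtain these results by one argument, which uses none of those tools and does not depend on the shape of $X$. It therefore proves Conjecture~\ref{conj} in general (Theorem~\ref{main}). We build a homomorphism from the invariant by choosing a Cuntz--Krieger family, and we turn it into an isomorphism by approximate intertwining. The one analytic step is the uniqueness result, Theorem~\ref{unique}.

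The conjecture was known for $AF$ algebras \cite{Ell}, and Eilers, Restorff, Ruiz and S{\o}rensen proved it for unital algebras by methods from symbolic dynamics \cite{ERRS}. Gabe and Ruiz \cite{GR} classified graph algebras with a purely infinite ideal and $AF$ quotient, and Bentmann and Meyer \cite{BM1} classified the purely infinite ones by a different invariant.

The work closest to ours is \cite{BM2}, where Bentmann and Meyer describe maps out of a graph algebra by projections and unitaries, as we do. They obtain uniqueness up to homotopy, and point out that this is too weak for an intertwining argument. We supply approximate unitary equivalence by R{\o}rdam's method for Cuntz algebras and simple Cuntz--Krieger algebras \cite{Ror1,Ror2}, which combines Rokhlin towers for the shift with a bound on exponential length (see also \cite{HO,BS}). The new observation is that this method does not need the relation $p_v=\sum s_es_e^*$. It can thus be applied to one strongly connected component of a graph at a time.

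\subsection{Primitive ideal spaces}

Throughout, $X$ is a finite $T_0$-space. A $C^*$-algebra $\A$ is \emph{tight over $X$} when an identification of $\Prim(\A)$ with $X$ is given. The ideals of $\A$ are then the algebras $\A(U)$ with $U$ open, and a locally closed set $Y=U\setminus U'$, with $U'\subseteq U$ open, determines the subquotient $\A(Y)=\A(U)/\A(U')$. A $*$-homomorphism $\varphi\colon\A\to\B$ is \emph{equivariant} if $\varphi(\A(U))\subseteq\B(U)$ for all open $U$, and it then induces maps $\varphi_Y\colon\A(Y)\to\B(Y)$.

We write $U_x$ for the smallest open set containing $x$. The set $U_x\setminus\{x\}$ is open, and every non-empty subset of $X$ has a relatively closed point. The \emph{support} of a projection $p\in\A$ is the open set $\supp p$ corresponding to the ideal generated by $p$.

\subsection{The invariant}

An isomorphism $\alpha\colon\FK{\A}\to\FK{\B}$ of \emph{filtered, ordered $K$-theory} is a family of graded group isomorphisms
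\[
\alpha_Y\colon K_*(\A(Y))\to K_*(\B(Y)),\qquad Y\subseteq X\text{ locally closed},
\]
which are order isomorphisms on $K_0$ and commute with the maps $\iota_*,\pi_*,\partial$ in the six term sequence associated to each relatively open subset of each $Y$. We also use the monoid $V(\A)$ of Murray--von Neumann classes of projections in $\A\otimes\K$.

\subsection{Graph $C^*$-algebras}

All graphs $E=(E^0,E^1,r,s)$ are countable. We call $E$ \emph{regular} if each vertex emits a finite, non-zero number of edges. In this case $C^*(E)$ is universal for mutually orthogonal projections $p_v$ and partial isometries $s_e$ with
\[
s_e^*s_e=p_{r(e)},\qquad p_v=\sum_{s(e)=v}s_es_e^*.
\]
A \emph{return path} at $v$ is a path of positive length from $v$ to $v$ which does not visit $v$ in between. \emph{Condition (K)} asks that each vertex on a cycle has at least two return paths. The subgraph \emph{spanned} by a set of vertices contains all edges between them.

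We collect the standard facts that we need.

\begin{theorem}\label{facts}
Let $E$ be a graph, assumed regular in {\rm(3)--(5)}.
\begin{enumerate}[\rm(1)]
\item $C^*(E)\otimes\K$ is the $C^*$-algebra of a regular graph \cite{DT,Tom}.
\item If $C^*(E)$ has finitely many ideals, then $E$ satisfies Condition (K). If $E$ satisfies Condition (K), then $C^*(E)$ has real rank zero \cite{Jeo}.
\item Assume Condition (K), let $\J\subsetneq\I$ be ideals, and let $G$ be spanned by the vertices with $p_v\in\I\setminus\J$. Then $G$ is regular, and sending generators to their cosets identifies $C^*(G)$ with a full corner of $\I/\J$ \cite[Section~4]{BPRS}.
\item If $C^*(E)$ is simple, it is $AF$ when $E$ has no cycle and purely infinite otherwise \cite[Section~5]{BPRS}.
\item $V(C^*(E))$ is separative and generated by the classes $[p_v]$. Two projections which generate the same ideal $\I$ and have the same class in $K_0(\I)$ are equivalent \cite[Section~7]{AMP}.
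\end{enumerate}
\end{theorem}

\section{General theory}

\subsection{Real rank zero}

Real rank zero passes to hereditary subalgebras and quotients. It provides approximate units of projections, and it allows projections to be lifted from quotients \cite{BP}. Recall also that the inclusion of a full corner in a separable $C^*$-algebra induces isomorphisms on $K$-theory \cite{Bro}. We write $\U(\D)$ for the unitary group of $\D$ and $\U_0(\D)$ for the component of the identity.

\begin{theorem}\label{rr0}
Let $\D$ be a unital $C^*$-algebra of real rank zero.
\begin{enumerate}[\rm(1)]
\item The unitaries with finite spectrum are dense in $\U_0(\D)$ \cite{Lin}.
\item If $V(\D)$ is separative, then $\U(\D)/\U_0(\D)\to K_1(\D)$ is bijective \cite{AGOR}.
\end{enumerate}
\end{theorem}

By (1), each $u\in\U_0(\D)$ has the form $\exp(\ii h)\exp(\ii h')$ with $h,h'$ self-adjoint and $\|h\|+\|h'\|\leq4$. So $u$ is joined to $1$ by a $4$-Lipschitz path $[0,1]\to\U_0(\D)$. Part (2) applies to each corner $pC^*(E)p$ when $E$ is regular and satisfies Condition~(K), since $V(pC^*(E)p)$ is a submonoid of $V(C^*(E))$.

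\subsection{Approximate intertwining}

We write $\varphi\approx\psi$ when two $*$-homomorphisms are approximately unitarily equivalent, with unitaries taken in the unitization of the target. This equivalence relation is compatible with composition. We use Elliott's argument in the following form.

\begin{theorem}[{\cite[Corollary~2.3.4]{Ror3}}]\label{intertwine}
Let $\A$ and $\B$ be separable, and let $\varphi\colon\A\to\B$ and $\psi\colon\B\to\A$ be $*$-homomorphisms with $\psi\circ\varphi\approx\id_\A$ and $\varphi\circ\psi\approx\id_\B$. Then $\varphi$ is approximately unitarily equivalent to an isomorphism.
\end{theorem}

\subsection{Homomorphisms from graph algebras}

Let $E$ be a regular graph. The material in this subsection is known (cf.~\cite{Ror2} and \cite{BM2}), and we include the short proofs.

\begin{lemma}\label{lift}
If $\B$ is stable, then every monoid homomorphism $\gamma\colon V(C^*(E))\to V(\B)$ is induced by a $*$-homomorphism $C^*(E)\to\B$.
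\end{lemma}

\begin{proof}
By stability there are mutually orthogonal projections $P_v\in\B$ with $[P_v]=\gamma[p_v]$. Since $[P_v]=\sum_{s(e)=v}[P_{r(e)}]$, there are partial isometries $S_e$ with $S_e^*S_e=P_{r(e)}$ and $\sum_{s(e)=v}S_eS_e^*=P_v$. The resulting $*$-homomorphism induces $\gamma$, because the classes $[p_v]$ generate $V(C^*(E))$.
\end{proof}

\begin{definition}
Let $\varphi\colon C^*(E)\to\B$ be a $*$-homomorphism, and let $u=(u_v)_{v\in E^0}$ with $u_v\in\U(\varphi(p_v)\B\varphi(p_v))$. The \emph{twist} $\varphi^u$ is the $*$-homomorphism given by
\[
\varphi^u(p_v)=\varphi(p_v),\qquad\varphi^u(s_e)=u_{s(e)}\varphi(s_e).
\]
\end{definition}

Twisting does not change the induced map on $V$. Every $*$-homomorphism $\psi$ that agrees with $\varphi$ on the vertex projections is a twist of $\varphi$, with $u_v=\sum_{s(e)=v}\psi(s_e)\varphi(s_e)^*$.

To see the effect on $K_1$, we recall how this group is computed. Let $\sA$ be the adjacency matrix of $E$, let $\Z E^0$ be the free abelian group on $E^0$, and let $\xi\in\Z E^0$ satisfy $\sA^t\xi=\xi$. Let $R_v$ be the row $(s_e)_{s(e)=v}$. Form the block diagonal matrix $T$ with $\xi_v$ blocks $R_v$ when $\xi_v>0$, and $-\xi_v$ blocks $R_v^*$ when $\xi_v<0$. Both $TT^*$ and $T^*T$ are diagonal matrices of vertex projections, and $\sA^t\xi=\xi$ says that each $p_v$ occurs equally often in the two. After permuting the columns of $T$ we thus have $TT^*=T^*T=:Q$. By \cite[Proposition~3.8]{CET}, the map $\xi\mapsto[T+1-Q]$ is an isomorphism from $\ker(\sA^t-1)$ onto $K_1(C^*(E))$, and we identify these groups.

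The image of $\sA^t-1$ is free, so $K_1(C^*(E))$ is a free direct summand of $\Z E^0$.

\begin{lemma}\label{twist}
For $\xi\in K_1(C^*(E))$ we have $K_1(\varphi^u)(\xi)=K_1(\varphi)(\xi)+\sum_v\xi_v[u_v]$.
\end{lemma}

\begin{proof}
Since $\varphi^u(R_v)=u_v\varphi(R_v)$, we have $\varphi^u(T)=d_+\varphi(T)d_-^*$. Here $d_\pm$ is the diagonal matrix obtained from $\varphi(Q)$ by replacing $\max(\pm\xi_v,0)$ of the entries $\varphi(p_v)$ by $u_v$, for each $v$. All three factors are unitaries in the corner given by $\varphi(Q)$, so their classes add.
\end{proof}

\section{Rokhlin towers}

In this section we construct towers for the shift of a finite graph. Results of this kind go back to \cite{BKRS}. We give a full proof, which is an arrangement of Kishimoto's argument with two towers \cite{Kis1,Kis2}.

\begin{assumption}\label{component}
$G$ is a finite, strongly connected graph which has at least one edge and is not a single cycle.
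\end{assumption}

The adjacency matrix $\sA$ of $G$ then has spectral radius $\rho>1$. Let
\[
\F_k=\bigoplus_{v,v'\in G^0}\mathsf M_{\sA^k(v,v')},
\]
with matrix units $\sE_{\mu,\nu}$ indexed by pairs of paths of length $k$ with $s(\mu)=s(\nu)$ and $r(\mu)=r(\nu)$. We include $\F_k$ unitally in $\F_{k+1}$, and define a unital endomorphism $\sigma$ of the $*$-algebra $\F=\bigcup_k\F_k$, by
\[
\sE_{\mu,\nu}=\sum_{s(e)=r(\mu)}\sE_{\mu e,\nu e},\qquad
\sigma(\sE_{\mu,\nu})=\sum_{r(e)=s(\mu)}\sE_{e\mu,e\nu}.
\]
The ranks of a projection $q\in\F_k$ in the summands form a $G^0\times G^0$ matrix $\sR$. In $\F_{k+1}$, the projections $q$ and $\sigma(q)$ have rank matrices $\sR\sA$ and $\sA\sR$, respectively.

\begin{lemma}\label{first}
Suppose that $\sA$ is primitive, and let $L\geq1$. There is a projection $p\in\F$ such that $p,\sigma(p),\dots,\sigma^{L-1}(p)$ are mutually orthogonal, and such that $[\sigma(p)]=[p]$ and $[1]\leq(L+1)[p]$ in $K_0(\F_k)$ for all large $k$.
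\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem there are a strictly positive row $a$ and column $b$ with $a\sA=\rho a$, $\sA b=\rho b$, $ab=1$ and $\rho^{-i}\sA^i\to ba$. Give the space of two-sided infinite paths the Markov measure
\[
\mathbb P(x_1\cdots x_l=\mu)=\rho^{-l}a_{s(\mu)}b_{r(\mu)}.
\]
It is non-atomic, and it is invariant and ergodic for the left shift $T$. The classical Rokhlin lemma (see \cite{Pet}) gives a Borel set $Y$ with $\mathbb P(Y)>1/(L+1)$ such that $Y,T^{-1}Y,\dots,T^{-(L-1)}Y$ are disjoint. We may take $Y$ clopen: approximate it in measure by a clopen set $Y'$, and pass to $Y'\setminus\bigcup_{j=1}^{L-1}T^{-j}Y'$. After a translation, $Y$ depends only on coordinates $1,\dots,l$. Its indicator function is then a diagonal projection $q\in\F_l$, and $q,\sigma(q),\dots,\sigma^{L-1}(q)$ are mutually orthogonal.

Let $\sR$ be the rank matrix of $q$, so that $\mathbb P(Y)=\rho^{-l}a\sR b$, and put $k=l+2i$. The rank matrix of $\sigma^i(q)$ in $\F_k$ is $\sA^i\sR\sA^i$, and $\rho^{-k}\sA^i\sR\sA^i\to\mathbb P(Y)\,ba$ as $i\to\infty$. Since $\rho>1$, there are positive integers $c,t$ with $1/(L+1)<c\rho^{-t}<\mathbb P(Y)$. For large $i$ we get, entry by entry,
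\[
\tfrac1{L+1}\sA^k\leq c\sA^{k-t}\leq\sA^i\sR\sA^i.
\]
Choose $p\leq\sigma^i(q)$ in $\F_k$ with rank matrix $c\sA^{k-t}$. This matrix commutes with $\sA$, so $[\sigma(p)]=[p]$. The unit has rank matrix $\sA^k$, so $[1]\leq(L+1)[p]$.
\end{proof}

For unital endomorphisms $\beta,\beta'$ of $\F$, we call $\beta'$ a \emph{$\delta$-perturbation} of $\beta$ if
\[
\Ad(w)\circ\beta'\circ\Ad(w^*)=\Ad(z)\circ\beta
\]
for some unitaries $w,z\in\F$ with $\|z-1\|\leq\delta$. A $\delta'$-perturbation of a $\delta$-perturbation is a $(\delta+\delta')$-perturbation. A unitary $y\in\F$ is \emph{supported on} a projection $q$ if $y-1\in q\F q$. The next lemma is a form of Berg's technique \cite{Ber}.

\begin{lemma}\label{berg}
If $q,\beta(q),\dots,\beta^{m-1}(q)$ are mutually orthogonal and $y$ is supported on $q$, then $\Ad(y)\circ\beta$ is a $\pi/m$-perturbation of $\beta$.
\end{lemma}

\begin{proof}
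Write $y=\exp(\ii h)$ with $h=h^*\in q\F q$ and $\|h\|\leq\pi$. The elements $h,\beta(h),\dots,\beta^{m-1}(h)$ are mutually orthogonal. Hence
\[
w=\exp\Bigl(-\ii\sum_{j=0}^{m-2}\bigl(1-\tfrac{j+1}m\bigr)\beta^j(h)\Bigr)
\quad\text{satisfies}\quad
wy\beta(w)^*=\exp\Bigl(\frac{\ii}{m}\sum_{j=0}^{m-1}\beta^j(h)\Bigr),
\]
and the last unitary is within $\pi/m$ of $1$.
\end{proof}

\begin{proposition}\label{towers}
Let $m\geq2$. There are a unitary $z\in\F$ with $\|z-1\|\leq4\pi/m$, a finite family $(g_i)_{i\in I}$ of projections in $\F$ with sum $1$, and a permutation $\tau$ of $I$ whose orbits all have at least $m$ elements, such that
\[
z\sigma(g_i)z^*=g_{\tau(i)}\qquad\text{for all }i\in I.
\]
\end{proposition}

\begin{proof}
Suppose first that $\sA$ is primitive. It suffices to find projections which are permuted in this way by a $4\pi/m$-perturbation of $\sigma$, as we can then conjugate them by $w$. We perturb three times.

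Put $n=m(m+1)$, take $p$ from Lemma~\ref{first} with $L=n+m$, and write $p_j=\sigma^j(p)$. The projections $p_0$ and $p_n$ are orthogonal and equivalent, so they are exchanged by a unitary $y_1$ supported on $p_0+p_n$. By Lemma~\ref{berg}, $\sigma_1=\Ad(y_1)\circ\sigma$ is a $\pi/m$-perturbation of $\sigma$. It permutes $p_0,\dots,p_{n-1}$ cyclically. Thus it cyclically permutes the projections
\[
q_j=p_j+p_{j+m}+\dots+p_{j+m^2},\qquad0\leq j<m,
\]
and it fixes $f=1-\sum_jq_j$, which is non-zero because $f\geq p_n$. Since
\[
[f]=[1]-n[p]\leq(m+1)[p]=[q_0],
\]
there is $x\in\F$ with $x^*x=f$ and $xx^*\leq q_0$.

Both $x$ and $\sigma_1^m(x)$ are partial isometries with source $f$ and range under $q_0$. Working in a finite-dimensional algebra $\F_k$, we find a unitary $y_2$ supported on $q_0$ with $y_2\sigma_1^m(x)=x$. By Lemma~\ref{berg}, $\sigma_2=\Ad(y_2)\circ\sigma_1$ is a $\pi/m$-perturbation of $\sigma_1$. It fixes $f$, and it cyclically permutes both the projections $q_j$ and the partial isometries $x_j=\sigma_1^j(x)\in q_j\F f$, $0\leq j<m$.

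Put $x_m=f$. The elements $x_ix_j^*$, $0\leq i,j\leq m$, are matrix units for a copy $M$ of $\mathsf M_{m+1}$. On $M$ we have $\sigma_2=\Ad(c)$, where $c$ is the matrix of a permutation with one $m$-cycle and one fixed point. The eigenvalues of $c$ are $\exp(2\pi\ii j/m)$, $0\leq j\leq m$. Let $c'\in M$ have the same eigenvectors, with eigenvalues $\exp(2\pi\ii j/(m+1))$. Then $\|c-c'\|\leq2\pi/m$. Moreover, $c'$ is unitarily equivalent to the matrix of an $(m+1)$-cycle, so $\Ad(c')$ cyclically permutes projections $f_0,\dots,f_m$ with sum $1_M$. Now
\[
\sigma_3=\Ad(c'c^*+1-1_M)\circ\sigma_2
\]
is a $4\pi/m$-perturbation of $\sigma$. It cyclically permutes $f_0,\dots,f_m$, and also the $m$ projections $q_j-x_jx_j^*$, whose sum is $1-1_M$. This settles the primitive case.

Suppose now that $G$ has period $d$. Let $q=\sum_v\sE_{v,v}$, where $v$ runs through one cyclic class of vertices. Then $q$ is central in $\F$, $\sigma^d(q)=q$, and $\sum_{j=0}^{d-1}\sigma^j(q)=1$. The pair $(q\F,\sigma^d)$ is the one associated to the graph whose vertices are those of the chosen class and whose edges are the paths of length $d$ between them. That graph is primitive with spectral radius $\rho^d>1$, so we obtain $z'$ and $(g_i)$ for it. The unitary $z'+1-q$ and the projections $\sigma^j(g_i)$, $0\leq j<d$, are then as required.
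\end{proof}

\section{A uniqueness theorem}

\subsection{One component}

\begin{assumption}\label{toeplitz}
In this subsection, $G$ is as in Assumption~\ref{component} and $\B$ is a $C^*$-algebra of real rank zero. We are given mutually orthogonal projections $(P_v)_{v\in G^0}$ in $\B$, and partial isometries $(S_e)_{e\in G^1}$ in $\B$ with mutually orthogonal ranges, such that
\[
S_e^*S_e=P_{r(e)},\qquad S_eS_e^*\leq P_{s(e)}.
\]
\end{assumption}

The algebra $\D=\bigoplus_vP_v\B P_v$ has real rank zero, and we denote its unit by $1$. For $a\in\D$ put
\[
\lambda(a)=\sum_{e\in G^1}S_eaS_e^*,\qquad\Lambda(a)=1+\lambda(a-1).
\]
Then $\lambda$ is a $*$-endomorphism of $\D$, possibly non-unital. Hence $\Lambda$ is a $1$-Lipschitz endomorphism of the group $\U_0(\D)$, and $\Lambda^k(a)=1+\lambda^k(a-1)$.

For paths of equal length $k\geq1$ we have $S_\mu^*S_\nu=\delta_{\mu,\nu}P_{r(\mu)}$. So there is a $*$-homomorphism $\theta_k\colon\F_k\to\D$ with $\theta_k(\sE_{\mu,\nu})=S_\mu S_\nu^*$. Its range commutes with $\lambda^k(\D)$, because
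\[
S_\mu S_\nu^*\lambda^k(a)=S_\mu aS_\nu^*=\lambda^k(a)S_\mu S_\nu^*.
\]
Checking on matrix units, we also get for $g\in\F_k$ that
\begin{equation}\label{theta}
\theta_k(1)=\lambda^k(1),\qquad
\lambda(\theta_k(g))=\theta_{k+1}(\sigma(g)),\qquad
\theta_{k+1}(g)=\theta_k(g)\lambda^{k+1}(1).
\end{equation}
The maps $\theta_k$ need not be compatible. By the last identity, however, $\theta_k$ and $\theta_{k+1}$ agree after multiplication by any element of $\lambda^{k+1}(\D)$, and this is all that we use.

\begin{lemma}\label{coboundary}
For each $u\in\U_0(\D)$ and $\varepsilon>0$ there is $w\in\U_0(\D)$ with $\|u\Lambda(w)-w\|<\varepsilon$.
\end{lemma}

\begin{proof}
Choose $m\geq2$ with $(8\pi+4)/m<\varepsilon$, and take $z$, $(g_i)_{i\in I}$ and $\tau$ from Proposition~\ref{towers}. Put $N=|I|$, and choose $k\geq1$ so that $z$ and all $g_i$ lie in $\F_k$. Set $u^{(0)}=1$ and $u^{(j)}=u\Lambda(u)\cdots\Lambda^{j-1}(u)$, so that
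\begin{equation}\label{cocycle}
u\Lambda(u^{(j)})=u^{(j+1)}=u^{(j)}\Lambda^j(u).
\end{equation}

We first find $a_i\in\U_0(\D)$, $i\in I$, with
\begin{equation}\label{orbit}
\|\Lambda^N(u)\Lambda(a_i)-a_{\tau(i)}\|\leq4/m.
\end{equation}
Identify an orbit of $\tau$ with $\Z/n\Z$, so that $\tau(j)=j+1$ and $m\leq n\leq N$. By Theorem~\ref{rr0}(1) there is a $4$-Lipschitz path $c\colon[0,1]\to\U_0(\D)$ from $1$ to $(u^{(n)})^*$. Put
\[
a_j=\Lambda^N(u^{(j)})\,\Lambda^{N-n+j}(c(j/n)),\qquad0\leq j\leq n.
\]
Then $a_0=1=a_n$. For $j<n$, \eqref{cocycle} gives
\[
\Lambda^N(u)\Lambda(a_j)=\Lambda^N(u^{(j+1)})\,\Lambda^{N-n+j+1}(c(j/n)),
\]
which is within $4/n$ of $a_{j+1}$. Doing this for each orbit proves \eqref{orbit}.

Next we assemble the $a_i$ along the towers. The projections $\theta_k(g_i)$ are mutually orthogonal and commute with $\lambda^k(\D)$, so
\[
\Theta\bigl((b_i)_{i\in I}\bigr)=1+\sum_{i\in I}\theta_k(g_i)\lambda^k(b_i-1)
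\]
defines a group homomorphism $\Theta\colon\U_0(\D)^I\to\U_0(\D)$, which is $1$-Lipschitz for the maximum norm. It sends a constant family $(b)_i$ to $\Lambda^k(b)$. Put $W=\Theta((a_i)_i)$ and $Z=1+\theta_{k+1}(z-1)$. The unitary $Z$ commutes with $\lambda^{k+1}(\D)$, and $\|Z-1\|\leq4\pi/m$. By \eqref{theta},
\begin{align*}
Z\Lambda(W)Z^*&=1+\sum_i\theta_{k+1}(z\sigma(g_i)z^*)\,\lambda^{k+1}(a_i-1)\\
&=1+\sum_i\theta_k(g_{\tau(i)})\,\lambda^k(\Lambda(a_i)-1)
=\Theta\bigl((\Lambda(a_{\tau^{-1}(i)}))_i\bigr).
\end{align*}
Applying $\Theta$ to \eqref{orbit} therefore gives $\|\Lambda^{k+N}(u)Z\Lambda(W)Z^*-W\|\leq4/m$, and so
\[
\|\Lambda^{k+N}(u)\Lambda(W)-W\|\leq(8\pi+4)/m<\varepsilon.
\]
Finally put $w=u^{(k+N)}W$. By \eqref{cocycle} we have $u\Lambda(w)=u^{(k+N)}\Lambda^{k+N}(u)\Lambda(W)$, which is within $\varepsilon$ of $w$.
\end{proof}

\subsection{Graphs satisfying Condition (K)}

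\begin{theorem}\label{unique}
Let $E$ be a regular graph satisfying Condition (K), let $\B$ have real rank zero, and let $\varphi\colon C^*(E)\to\B$ be a $*$-homomorphism. If $u_v\in\U_0(\varphi(p_v)\B\varphi(p_v))$ for all $v\in E^0$, then $\varphi^u\approx\varphi$.
\end{theorem}

\begin{proof}
Write $P_v=\varphi(p_v)$ and $S_e=\varphi(s_e)$. Let $\varepsilon>0$ and a finite set $H\subseteq E^0$ be given. For each $v\in H$ on a cycle of $E$, add to $H$ the vertices of two return paths at $v$. The added vertices lie in the same strongly connected component as $v$. Hence each strongly connected component of the finite graph spanned by the enlarged set $H$ either satisfies Assumption~\ref{component} or is a single vertex with no edges. Order the components so that edges between different components go from later ones to earlier ones.

Put $w_v=P_v$ for $v\notin H$. We choose $w_v\in\U_0(P_v\B P_v)$ for $v\in H$, one component at a time, so that
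\begin{equation}\label{goal}
\Bigl\|u_v\sum_{s(e)=v}S_ew_{r(e)}S_e^*-w_v\Bigr\|<\varepsilon.
\end{equation}
When we reach a component $G$, the unitary $w_{r(e)}$ has already been chosen for every edge $e$ of $E$ that leaves $G$. If $G$ is a single vertex $v$ with no edges, we can thus define $w_v$ so that the left hand side of \eqref{goal} is zero. Otherwise, form $\D$, $\lambda$ and $\Lambda$ for $G$, and put
\[
\tilde u=\Bigl(\sum_{v\in G^0}u_v\Bigr)\Bigl(\lambda(1)+\sum_{s(e)\in G^0,\ r(e)\notin G^0}S_ew_{r(e)}S_e^*\Bigr).
\]
Deforming each $u_v$ and each $w_{r(e)}$ to the unit of its corner shows that $\tilde u\in\U_0(\D)$. For any $w_G=\sum_{v\in G^0}w_v\in\U_0(\D)$ we have
\[
\tilde u\Lambda(w_G)=\sum_{v\in G^0}u_v\sum_{s(e)=v}S_ew_{r(e)}S_e^*.
\]
So Lemma~\ref{coboundary}, applied to $\tilde u$, gives \eqref{goal} for all $v\in G^0$.

The unitary $w=1+\sum_{v\in H}(w_v-P_v)$ in the unitization of $\B$ commutes with every $P_v$, and $wS_ew^*=w_{s(e)}S_ew_{r(e)}^*$. If $s(e)=v\in H$, then multiplying the element in \eqref{goal} on the right by $S_ew_{r(e)}^*$ gives $\|u_vS_e-wS_ew^*\|<\varepsilon$. As $H$ and $\varepsilon$ were arbitrary, $\varphi^u\approx\varphi$.
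\end{proof}

\section{Classification}

\begin{assumption}\label{stable}
Until Theorem~\ref{main}, $\A=C^*(E)$ and $\B=C^*(F)$ are stable, and $E$ and $F$ are regular graphs satisfying Condition (K). We denote the generators of $\B$ by $q_v$ and $t_e$.
\end{assumption}

\subsection{Recognizing isomorphisms}

\begin{proposition}\label{rigid}
Let $\varphi\colon\A\to\B$ be a $*$-homomorphism such that
\begin{enumerate}[\rm(a)]
\item $V(\varphi)\colon V(\A)\to V(\B)$ is bijective, and
\item $\varphi$ induces a bijection $K_1(p\A p)\to K_1(\varphi(p)\B\varphi(p))$ for each projection $p\in\A$.
\end{enumerate}
Then $\varphi$ is approximately unitarily equivalent to an isomorphism.
\end{proposition}

\begin{proof}
By Lemma~\ref{lift} there is $\psi\colon\B\to\A$ with $V(\psi)=V(\varphi)^{-1}$. Choose $x_v\in\B$ with $x_v^*x_v=\varphi(\psi(q_v))$ and $x_vx_v^*=q_v$, and define an endomorphism $\chi$ of $\B$ by
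\[
\chi(q_v)=q_v,\qquad\chi(t_e)=x_{s(e)}\varphi(\psi(t_e))x_{r(e)}^*.
\]
Any finite sum of distinct $x_v$ is a partial isometry. It extends to a unitary in the unitization, since equivalent projections in a stable $C^*$-algebra are unitarily equivalent. Hence $\chi\approx\varphi\circ\psi$.

As $\chi$ fixes the vertex projections, $\chi=\id_\B^u$ for some $u_v\in\U(q_v\B q_v)$. Replacing $\psi$ by a twist $\psi^c$ replaces $u_v$ by $x_v\varphi(c_v)x_v^*u_v$. By (b) and Theorem~\ref{rr0}(2) we can choose $c_v\in\U(\psi(q_v)\A\psi(q_v))$ so that this unitary lies in $\U_0(q_v\B q_v)$. After this replacement, Theorem~\ref{unique} gives $\varphi\circ\psi\approx\id_\B$.

It follows that $\varphi\circ\psi$ induces the identity on $K_1(\I)$ for each ideal $\I$ of $\B$. If $\I$ is generated by a projection $q$, then $q$ and $\varphi(\psi(q))$ both define full corners of $\I$, so $\varphi\circ\psi$ induces a bijection between the $K_1$-groups of these corners. Thus $\psi$ also satisfies (a) and (b). The argument above, applied to $\psi$, gives $\varphi'\colon\A\to\B$ with $\psi\circ\varphi'\approx\id_\A$. Then $\varphi\approx\varphi\circ\psi\circ\varphi'\approx\varphi'$, so $\psi\circ\varphi\approx\id_\A$, and Theorem~\ref{intertwine} applies.
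\end{proof}

\subsection{Lifting the invariant}

Suppose now that $\A$ and $\B$ are tight over $X$. For $x\in X$, let $E_x$ be spanned by the vertices with $\supp p_v=U_x$, that is, with $p_v\in\A(U_x)\setminus\A(U_x\setminus\{x\})$. These graphs are mutually disjoint, and $C^*(E_x)$ is a full corner of the simple algebra $\A(\{x\})$ by Theorem~\ref{facts}(3). Define $F_x$ in the same way.

We first recover $V$ from the invariant (cf.~\cite[Section~4]{BM2}).

\begin{lemma}\label{monoid}
Let $\alpha\colon\FK{\A}\to\FK{\B}$ be an isomorphism. For each projection $p\in\A$, with support $U$, there is a projection $q\in\B$ with support $U$ and $[q]=\alpha_U[p]$ in $K_0(\B(U))$. The assignment $[p]\mapsto[q]$ is an isomorphism $\gamma\colon V(\A)\to V(\B)$.
\end{lemma}

\begin{proof}
Since $\alpha_U$ is positive and $\B(U)$ is stable, $\alpha_U[p]=[q]$ for a projection $q\in\B(U)$. Choose such a $q$ with maximal support, and suppose that $\supp q\neq U$. Take a relatively closed point $x$ of $U\setminus\supp q$. It is closed in $U$, and $q$ maps to $0$ in the quotient $\B(\{x\})$ of $\B(U)$.

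The image of $p$ in $\A(\{x\})$ is therefore a non-zero projection with trivial $K_0$-class. So $\A(\{x\})$ is not $AF$. By Theorem~\ref{facts}(4) it is purely infinite, and hence every element of $K_0(\A(\{x\}))$ is positive. The same then holds for $\B(\{x\})$, which is consequently not $AF$. Thus $F_x$ contains a cycle.

Let $v$ be a vertex on this cycle, and let $\mu\neq\nu$ be return paths at $v$. The projection $q'=q_v-t_\mu t_\mu^*$ has class $0$ in $K_0(\B(U_x))$. It dominates $t_\nu t_\nu^*$, which is equivalent to $q_v$, so $\supp q'=U_x\subseteq U$. Then $q\oplus q'$ represents $\alpha_U[p]$ and has larger support than $q$, a contradiction. Hence $\supp q=U$.

By Theorem~\ref{facts}(5), $q$ is unique up to equivalence. The map $\gamma$ is additive, because the support of a direct sum is the union of the supports and $\alpha$ commutes with $\iota_*$. The same construction for $\alpha^{-1}$ gives its inverse.
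\end{proof}

\begin{theorem}\label{main}
Let $\A$ and $\B$ be graph $C^*$-algebras which are tight over a finite $T_0$-space $X$, and let $\alpha\colon\FK{\A}\to\FK{\B}$ be an isomorphism. Then $\A\otimes\K\cong\B\otimes\K$. The isomorphism can be chosen to be equivariant and to induce $\alpha$ on $K_0$ of every subquotient and on $K_1$ of every simple subquotient.
\end{theorem}

\begin{proof}
By Theorem~\ref{facts}(1) and (2), we may stabilize and work under Assumption~\ref{stable}. By Lemmas~\ref{monoid} and~\ref{lift} there is $\varphi\colon\A\to\B$ with $V(\varphi)=\gamma$. Ideals are generated by projections and $\gamma$ preserves supports, so $\varphi$ is equivariant. By real rank zero, $K_0(\A(U\setminus U'))$ is generated by images of projections in $\A(U)$. Since $\alpha$ commutes with $\iota_*$ and $\pi_*$, we get $K_0(\varphi_Y)=\alpha_Y$ for all locally closed $Y$. All of this holds equally for every twist of $\varphi$.

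We now correct $\varphi$ on $K_1$. Fix $x\in X$, and put
\[
\delta_x=\alpha_{\{x\}}-K_1(\varphi_{\{x\}})\colon K_1(\A(\{x\}))\to K_1(\B(\{x\})).
\]
Consider the exact sequence
\[
K_1(\B(U_x))\xrightarrow{\ \pi_*\ }K_1(\B(\{x\}))\xrightarrow{\ \partial\ }K_0(\B(U_x\setminus\{x\})).
\]
Both $\alpha$ and $K_*(\varphi)$ commute with $\partial$, and they agree on $K_0$. Hence $\partial\circ\delta_x=0$, and $\delta_x$ takes values in the image of $\pi_*$. The group $K_1(\A(\{x\}))=K_1(C^*(E_x))$ is a free direct summand of $\Z E_x^0$. We can therefore lift $\delta_x$ through $\pi_*$ and extend the lift to a homomorphism
\[
\eta_x\colon\Z E_x^0\to K_1(\B(U_x)).
\]
For $v\in E_x^0$, the projection $\varphi(p_v)$ is full in $\B(U_x)$. By Theorem~\ref{rr0}(2) there is $u_v\in\U(\varphi(p_v)\B\varphi(p_v))$ with class $\eta_x(v)$ in $K_1(\B(U_x))$.

The sets $E_x^0$ are disjoint, so we can make these choices for all $x$ at once. Put $u_v=\varphi(p_v)$ at the remaining vertices. On $C^*(E_x)$, the map $(\varphi^u)_{\{x\}}$ is the twist of $\varphi_{\{x\}}$ by the images of the $u_v$, $v\in E_x^0$. Lemma~\ref{twist} gives, for $\xi\in K_1(C^*(E_x))$,
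\[
K_1((\varphi^u)_{\{x\}})(\xi)=K_1(\varphi_{\{x\}})(\xi)+\pi_*(\eta_x(\xi))=\alpha_{\{x\}}(\xi).
\]

It follows that $K_1((\varphi^u)_U)$ is bijective for every open $U$. Indeed, use induction on $|U|$, and apply the five lemma to the six term sequences for $U\setminus\{x\}\subseteq U$, where $x$ is a relatively closed point of $U$. A projection $p$ with support $U$ is full in $\A(U)$, and $\varphi^u(p)$ is full in $\B(U)$. Thus $\varphi^u$ satisfies (a) and (b) of Proposition~\ref{rigid}, and is approximately unitarily equivalent to an isomorphism. That isomorphism induces the same maps as $\varphi^u$ on ideals and on the $K$-theory of subquotients.
\end{proof}

\section{Summary of results}

Theorem~\ref{main} proves Conjecture~\ref{conj}. The table lists the main results of \cite{ERR} with the restrictions under which they were obtained there. Each is a special case of Theorem~\ref{main}, and each remains true with the restrictions removed.

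\begin{center}
\begin{tabular}{|l|l|p{5.4cm}|}\hline
Space $X$&Result in \cite{ERR}&Restrictions in \cite{ERR}\\\hline\hline
Fan with a least point&Theorem 3.7&The $AF$ points form a non-empty closed set\\\hline
Fan with a greatest point&Theorem 3.15&That point is $AF$, and each arm is $AF$ or $\mathcal O_\infty$-absorbing\\\hline
Fan with one-point arms&Theorems 3.10, 3.17&$\alpha$ lifts to a $KK(X)$-equivalence\\\hline
At most three points&Sections 6.1--6.3&Finitely generated $K$-theory in two cases\\\hline
Four points&Section 6.4&103 of the 125 cases, some requiring unitality or finitely generated $K$-theory\\\hline
\end{tabular}
\end{center}

\end{document}
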